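# Optimal Online Exp-Concave Optimization without Gradient Bounds at the Cost of Online Newton Step

Claude

*Autonomous unpublished manuscript*

## Abstract

Two classical algorithms attain logarithmic regret for $\alpha$-exp-concave losses in $d$ dimensions. Continuous exponential weights has the optimal regret $O(\alpha^{-1}d\log T)$ for all such losses, but it stores every one of them. Online Newton Step stores $O(d^2)$ numbers, but its regret grows with the size of the gradients. We show that one algorithm can have both advantages.

On every convex body given by a membership oracle, our algorithm reads one subgradient per round and has regret $O(\alpha^{-1}\{d\log T+\log(1/\delta)\})$ with probability $1-\delta$ against an adaptive adversary. The losses need not be bounded, Lipschitz, smooth or self-concordant. The algorithm stores $O(d^2)$ numbers. Its total running time is $O(Td^2)$ plus a term polynomial in $d$ and polylogarithmic in $T/\delta$ and in the aspect ratio of the body.

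## 1 Introduction

Exp-concavity is the standard condition for logarithmic regret in online convex optimization. It covers portfolio selection, prediction with mixture models, and quantum state estimation under logarithmic loss. Hazan et al. (2007) gave two general methods.

- Exponentially weighted online optimization (EWOO) has regret $O(\alpha^{-1}d\log T)$ with no further assumption. Every round requires an integral involving all past losses.
- Online Newton Step (ONS) is recursive. Its regret is $O\{(\alpha^{-1}+GD)d\log T\}$, where $G$ bounds the gradients and $D$ is the diameter of the domain. In the three examples above, $G$ is infinite.

Removing $G$ while keeping the algorithm cheap has mostly been studied for portfolios (Luo et al., 2018; van Erven et al., 2020). For that problem, Jouanne et al. (2026) recently obtained the optimal regret at a cost per round independent of $T$. This line of work relies on the explicit logarithmic barrier of the domain. For general exp-concave losses on a general body, we know of no algorithm whose regret is free of $G$ and polylogarithmic in $T$, and whose cost per round is polynomial in $d$ and $\log T$.

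We give such an algorithm, with regret of the optimal order, and call it sketched exponential weights (SEW). Our contributions are as follows.

(a) SEW attains the regret of EWOO, up to a constant factor, from subgradients alone. The bound does not depend on the gradients or on the shape of the domain.

(b) It stores $O(d^2)$ numbers, as ONS does. Even for portfolios, the best previous memory bound at the optimal regret was $O(d^3)$.

(c) All rounds but $O(d\log^2(T/\delta))$ cost $O(d^2)$ operations and involve no projection or oracle call. The others take time polynomial in $d$ and logarithms of the remaining parameters.

(d) We introduce two tools. A supermartingale compresses any number of logarithmic losses into two affine functions. A pruning lemma shows that $O(d)$ curved terms suffice in the exponent of the weights.

Section 2 states the problem and reviews earlier work. Section 3 describes the algorithm, and Section 4 gives its guarantees. Section 5 contains applications, and Section 6 discusses limitations. The proofs are in the Supplement.

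## 2 Literature review

Let $K\subset\mathbb R^d$ be a convex body. In round $t=1,\dots,T$, the learner plays $x_t$ in the interior of $K$. The adversary then selects $f_t:K\to\mathbb R\cup\{+\infty\}$ and reveals a subgradient $g_t\in\partial f_t(x_t)$. The regret is
$$\mathrm{Reg}_t=\sup_{u\in K}\sum_{s\le t}\{f_s(x_s)-f_s(u)\}.$$
A loss $f$ is $\alpha$-exp-concave if $e^{-\alpha f}$ is concave.

EWOO extends the universal portfolio of Cover (1991). It can be implemented by sampling (Kalai and Vempala, 2002), at a cost per round polynomial in $T$. Recent versions of ONS reduce the cost of its projection step (Mhammedi and Gatmiry, 2023; Wang et al., 2026; Bai et al., 2026), and they all keep the gradient bound.

For portfolios, Zimmert et al. (2022) and Mhammedi and Rakhlin (2022) obtained regret $d^2\,\mathrm{polylog}\,T$ at a cost polynomial in $d$ and $\log T$. Jézéquel et al. (2022) obtained the optimal regret at a cost per round linear in $T$. Jouanne et al. (2026) removed this dependence on $T$ by keeping $O(d^2)$ past rounds, and asked whether $O(d)$ could suffice. Table 1 compares these results with ours.

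| Method | Losses | Regret ($\alpha=1$) | Memory | Time per round |
|---|---|---|---|---|
| EWOO | all exp-concave | $d\log T$ | all past losses | $\mathrm{poly}(d,T)$ |
| ONS (Bai et al., 2026) | bounded gradients | $(1+GD)d\log T$ | $d^2$ | $d^2$ and a projection |
| Zimmert et al. (2022) | portfolios | $d^2\log^2T$ | $\mathrm{poly}(d)$ | $\mathrm{poly}(d)$ |
| Jézéquel et al. (2022) | portfolios | $d\log T$ | $dT$ | $d^2T$ |
| Jouanne et al. (2026) | portfolios | $d\log T$ | $d^3$ | $d^5$ |
| SEW | all exp-concave | $d\log T$ | $d^2$ | $d^2+\mathsf P/T$ on average |

*Table 1. Orders of growth for $T\ge d$. Logarithmic factors in the costs of earlier methods are omitted. The quantity $\mathsf P$ is defined in Theorem 2.*

We count operations and registers on a real RAM with unit-cost elementary functions and uniform random numbers. We write $\mathbb B$ for the Euclidean unit ball and $\|a\|_C=(a^\top Ca)^{1/2}$.

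Put $\xi=1/(T+1)$ and $K_0=(1-\xi)K$, and let $\nu$ be the uniform distribution on $K_0$. For a convex function $F$, define
$$Z(F)=\int e^{-F}\,d\nu,\qquad d\pi_F=e^{-F}d\nu/Z(F).$$
The mean and covariance of $\pi_F$ are $\mu_F$ and $\Sigma_F$.

## 3 Methodology

### 3.1 Linearization and random signs

The tangent inequality for the concave function $e^{-\alpha f_t}$ at $x_t$ reads
$$0\le e^{\alpha\{f_t(x_t)-f_t(u)\}}\le1+\alpha g_t^\top(x_t-u),\qquad u\in K.$$
For $\gamma\in(0,1]$, let $a_t=\gamma\alpha g_t$ and $z_t(u)=a_t^\top(x_t-u)$. With Bernoulli's inequality, we obtain for all $u\in K$
$$z_t(u)\ge-\gamma,\qquad \alpha\{f_t(x_t)-f_t(u)\}\le\gamma^{-1}\log\{1+z_t(u)\}.\tag{3.1}$$

ONS bounds $\log(1+z)$ by a concave quadratic, which is possible only for bounded $z$. We use a random bound that is valid on the whole half-line. For a uniform sign $\epsilon$, any $s\in\mathbb R$ and any $z\ge-1$,
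$$\mathbb E\cosh(s+\epsilon z/2)=\cosh(s)\cosh(z/2),\qquad(1+z)e^{-z}\cosh(z/2)\le1.\tag{3.2}$$
The inequality is Lemma 1. Accordingly, we summarize a block of consecutive rounds by the two affine functions
$$H=\sum_tz_t,\qquad S=\tfrac12\sum_t\epsilon_tz_t,$$
and replace $\sum_t\log(1+z_t)$ by $H-\log\cosh S$. By (3.2), the exponential of the error is a supermartingale at every $u\in K$.

### 3.2 The algorithm

Fix the constants
$$\lambda=10^{-3},\qquad\kappa=10^{-4},\qquad\eta=10^{-6},\qquad n=200d/(\eta\kappa),$$
and set
$$\Lambda=\log(4T/\delta),\qquad A=2\eta^{-1}d\log(T+1)+2\Lambda,\qquad J=\lceil3A/(2\kappa)\rceil.$$

SEW maintains a convex function
$$F=\text{an affine function}+\eta\sum_j\log\cosh S_j,$$
with at most $n$ *curved terms* $\eta\log\cosh S_j$, where each $S_j$ is affine.

A pair $(m,C)$ is *accurate for $F$* if
$$\|m-\mu_F\|_{\Sigma_F^{-1}}\le\kappa/2,\qquad\Sigma_F\preceq C\preceq2\Sigma_F.$$
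Given such a pair, put $|a|=\|a\|_C$ for a vector $a$, and $\|\ell\|^2=\ell(m)^2+|\nabla\ell|^2$ for an affine function $\ell$.

> **Algorithm 1 (SEW).** Run phases $k=3,4,\dots$, and stop after round $T$. Phase $k$ starts with $\gamma=2^{-k}$ and $F\equiv0$. It consists of $J$ blocks of the following form.
>
> 1. Compute an accurate pair $(m,C)$ for $F$. Set $h=0$ and $H\equiv S\equiv0$.
> 2. While $|h|<1$ and $\|S\|<1$, play the next round $t$:
>    - play $x_t=m-\lambda Ch$ and receive $g_t$;
>    - draw a fresh uniform sign $\epsilon_t$;
>    - add $a_t$ to $h$, $z_t$ to $H$, and $\epsilon_tz_t/2$ to $S$.
> 3. Replace $F$ by $F+\eta(\log\cosh S-H)$.
> 4. If $F$ now has $n$ curved terms, prune it as follows. Compute an accurate pair $(m',C')$ for $F$. Let $F^{(j)}$ be $F$ with its $j$th curved term replaced by the tangent of that term at $m'$. Estimate each $\rho_j=Z(F)/Z(F^{(j)})$ within $10d/n$. Replace $F$ by the $F^{(j)}$ with the largest estimate.

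The estimates in steps 1 and 4 come from log-concave sampling (Proposition A.1). Each is allowed to fail with probability $\delta/\{2T(n+2)\}$.

### 3.3 Connections and differences

Three effects drive the analysis. First, $x_t$ stays close to the centroid of a log-concave distribution on $K$. The one-sided constraint in (3.1) then bounds $|a_t|$, however large $g_t$ is in the Euclidean norm.

Second, every completed block decreases $\log Z(F)$ by a constant, in an amortized sense. If the block ends because $S$ is large, the new curved term supplies the decrease. If it ends because $h$ is large, the gradient steps inside the block supply it.

Third, after $J$ blocks the learner is therefore ahead of every comparator. This lead pays for halving $\gamma$, so there are few phases.

Several ingredients have precedents.

- The tangent inequality is from Hazan et al. (2007), and the volume argument is from Blum and Kalai (1999).
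- Exponential weights on surrogate losses are studied by van der Hoeven et al. (2018).
- Signed sums are a classical sketch (Alon et al., 1999), also used for robust losses (Clarkson and Woodruff, 2015). Integrating a supermartingale over its parameter is the method of mixtures (Robbins, 1970).
- Discarding unimportant constraints and sampling centroids are cutting-plane techniques (Vaidya, 1996; Bertsimas and Vempala, 2004).
- Restarts financed by negative regret appear in Luo et al. (2018), Zimmert et al. (2022) and Jouanne et al. (2026).

## 4 Theory

**Assumption 1 (Domain).** The set $K$ is compact, convex and given by a membership oracle. It satisfies $r\mathbb B\subset K\subset R\mathbb B$ for known $r,R>0$.

**Assumption 2 (Losses).** For a known $\alpha>0$, each $e^{-\alpha f_t}$ is concave on $K$ and not identically zero. The pair $(f_t,g_t)$ may depend on $x_t$ and on the entire past, including the random numbers already drawn by the learner.

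Assumption 2 implies that $f_t$ is convex and finite in the interior of $K$, so a subgradient exists there. The loss may be nondifferentiable, and it may be infinite on the boundary.

### 4.1 Regret

**Theorem 1 (Optimal regret).** *Suppose Assumptions 1 and 2 hold. Let $T\ge2$ and $\delta\in(0,1/2)$. With probability at least $1-\delta$, all plays of Algorithm 1 lie in $K_0$, and*
$$\max_{t\le T}\mathrm{Reg}_t\le\frac{8A}{\alpha}=O\left(\frac{d\log T+\log(1/\delta)}{\alpha}\right).$$
*The implied constant is absolute.*

The order cannot be improved. For portfolios on a $d$-dimensional simplex, the minimax regret is $(d/2)\log T+O_d(1)$ (Ordentlich and Cover, 1998). Dividing the losses by $\alpha$ gives the factor $1/\alpha$. Randomization does not evade this bound, because the adversary sees $x_t$.

### 4.2 Memory and time

**Theorem 2 (Cost).** *Under the conditions of Theorem 1, Algorithm 1 uses $O(d^2)$ registers. There is a quantity*
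$$\mathsf P=\mathrm{poly}\{d,\log(T/\delta),\log(R/r)\}$$
*such that the following hold on the event in Theorem 1.*

*(a) At most $J(1+\log_2T)$ blocks are started.*

*(b) The algorithm performs $O(Td^2)+\mathsf P$ operations and at most $\mathsf P$ membership queries in total.*

*(c) No single round takes more than $\mathsf P$ operations.*

The average cost of a round is thus $O(d^2)$ once $T\ge\mathsf P$. This is the cost of the matrix update in ONS.

**Remark 1 (Feasibility on the failure event).** One additional query per round makes the plays feasible with certainty. Test whether $x_t\in K_0$. If the test ever fails, play the origin from then on.

## 5 Applications

**Example 1 (Portfolios with constraints and frictions).** Let $K$ be a convex set of admissible portfolios. Let $f_t=-\log w_t$, where the gross return $w_t\not\equiv0$ is any nonnegative concave function. This permits convex risk constraints and convex costs that depend on the portfolio held. Since $\alpha=1$, SEW has regret $O(d\log T)$ with $O(d)$ stored vectors. For linear returns on the simplex, this is the amount of storage that Jouanne et al. (2026) ask about. Unlike their algorithm, SEW is randomized and its worst round depends on $\log T$.

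**Example 2 (Quantum states).** Let $K$ be the set of $N\times N$ density matrices, and let $f_t(X)=-\log\operatorname{tr}(E_tX)$ with $0\ne E_t\succeq0$. Here $d=N^2-1$ and $\alpha=1$, and $R/r\le N$ around the center $I/N$. SEW has regret $O(N^2\log T)$ at a cost per round polynomial in $N$ and $\log T$. Zimmert et al. (2022) obtain $O(N^3\log^2T)$ at such a cost. The $O(N^2\log T)$ algorithm of Tseng et al. (2023) works with all past measurements.

**Example 3 (Barrier losses).** A self-concordant barrier with parameter $\vartheta$ is $(1/\vartheta)$-exp-concave. SEW therefore has regret $O(\vartheta d\log T)$ for such losses. Tsai et al. (2022) study this class under an additional relative smoothness condition. They obtain regret of order $\sqrt T$ by mirror descent and point out the cost of using EWOO instead.

## 6 Discussion

A gradient bound is not needed to combine the optimal regret for exp-concave losses with the memory and amortized time of ONS.

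The result concerns orders of growth. The constants are very large and $\mathsf P$ has high degree, so Algorithm 1 is not practical as stated. It requires $\alpha$ and $T$, and we have not analyzed finite precision. It remains open whether a deterministic algorithm can achieve the same regret with $O(d^2)$ memory, and whether $O(d^2)$ time can be guaranteed in every round.

---

# Supplement

Section A describes the sampling subroutine. Section B proves the theorems from the lemmas in Section C.

## A Log-concave sampling

Linear images of log-concave measures are log-concave (Prékopa's theorem). We also use the following facts from Lovász and Vempala (2007, Section 5). If $Y$ is a real log-concave random variable with standard deviation $\sigma>0$, then

- **(F1)** $\mathbb P(Y\ge\mathbb EY)\ge1/e$;
- **(F2)** the density of $Y$ is at most $1/\sigma$;
- **(F3)** $\mathbb P(|Y-\mathbb EY|>y\sigma)\le e^{1-y}$ for $y\ge0$.

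For sampling, we use a consequence of Theorem 1.1 of Lovász and Vempala (2006).

- **(F4)** Let $\pi$ be log-concave, with covariance within a constant factor of the identity. Start hit-and-run from a law whose density with respect to $\pi$ is at most $M$. After $O(d^3\log^5(Md/\zeta))$ steps, its law is within total variation distance $\zeta$ of $\pi$.

A step of hit-and-run samples a one-dimensional log-concave density on a chord. It is implemented by binary search and rejection, with cost polylogarithmic in the accuracy and scale parameters (Lovász and Vempala, 2007).

The next proposition is a version of their rounding procedure. We include the argument to record the memory it needs.

**Proposition A.1.** *Let $F$ be convex and $L$-Lipschitz. Suppose that $F$ and a function $\varphi:K_0\to[0,1]$ can be evaluated with $O(d^2)$ operations and registers. With probability at least $1-\zeta$, one can compute an accurate pair for $F$ and estimate $\int\varphi\,d\pi_F$ to any fixed constant accuracy. This takes $O(d^2)$ registers and*
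$$\mathrm{poly}\{d,\log(R/r),\log(2+LR),\log(1/\zeta)\}$$
*operations and queries.*

*Proof.* For the analysis, normalize $\min_{K_0}F=0$. Shrinking $K_0$ toward a minimizer gives
$$Z(\beta'F)\ge(\beta/\beta')^dZ(\beta F),\qquad0<\beta\le\beta'.\tag{A.1}$$

Consider distributions $\pi_0,\dots,\pi_N$ with densities proportional to $e^{-\beta F}$ on $K_0\cap s\mathbb B$. First keep $\beta=0$ and increase $s$ from $r/2$ to $R$ by factors of at most $2^{1/d}$. Then set $\beta=\min\{1,1/(2LR)\}$ and increase it to $1$ by factors of at most $1+1/d$. Thus $\pi_0$ is uniform on a ball, $\pi_N=\pi_F$, and $N$ is polynomial in the stated parameters.

Of two consecutive densities, one is at most $e$ times the other. This follows from comparing volumes while $s$ grows, from $\beta F\le1$ at the first positive $\beta$, and from (A.1) afterwards.

If $\pi'\le e\pi$, then their covariances satisfy $\Sigma'\preceq e\Sigma$. Also $\Sigma'\succeq\Sigma/(12e^2)$, by (F2) and because a density bounded by $c$ has variance at least $1/(12c^2)$. Hence an accurate covariance estimate for $\pi_{i-1}$ gives coordinates in which (F4) applies to $\pi_i$.

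To start the walk, keep one sample $y$ from $\pi_{i-1}$. By (A.1), $\int e^{\beta F/2}d\pi_{\beta F}\le2^d$. So, except with probability $\zeta'$, we have $\beta F(y)=O(d+\log(1/\zeta'))$ for the value of $\beta$ at stage $i$. Start from the uniform law on
$$(1-\tau)y+\tau(r/2)\mathbb B,\qquad\tau=1/(2+2LR).$$
Its density with respect to $\pi_i$ is at most $M=e^{\beta F(y)+1}\{2R/(\tau r)\}^d$. Therefore $\log M$ is polynomial.

Independent runs now produce samples one at a time. We keep only running sums of the samples, of their outer products and, at the last stage, of $\varphi$. Couple the samples to exact ones, truncate using (F3), and apply Hoeffding's inequality entrywise in isotropic coordinates. Polynomially many samples then give the required estimates at each stage.

Choose all failure probabilities and total variation errors to sum to $\zeta$. Only a constant number of matrices and vectors is stored. ∎

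## B Proof of theorems

### B.1 Proof of Theorem 1

There are at most $T$ blocks, each with at most $n+2$ estimates. Proposition A.1 applies to all of them. For the $\rho_j$, this is because
$$\rho_j=\int e^{F^{(j)}-F}\,d\pi_{F^{(j)}},\qquad F^{(j)}\le F.$$
Hence all estimates are correct with probability at least $1-\delta/2$. We stop all processes below at the first incorrect estimate. Until that time, the plays lie in $K_0$ by Lemma 2.

Fix a phase and a round $t$ in it. Sums over $s$ run over the rounds of this phase up to $t$. Sums over $i$ run over its blocks so far, including an unfinished one. Let $h_i,H_i,S_i$ be the current or final values in block $i$. Norms are those of the block concerned.

**Step 1: two supermartingales.** For $u\in K$, define
$$M_t(u)=\prod_s\{1+z_s(u)\}e^{-z_s(u)}\prod_i\cosh S_i(u).$$
The sign $\epsilon_s$ is drawn after $z_s$ is determined, and a new block starts with $\cosh0=1$. By (3.1) and (3.2), $M_t(u)$ is a nonnegative supermartingale starting at $1$. So is its integral with respect to $\nu$. By Ville's inequality, with probability at least $1-e^{-\Lambda}$,
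$$\int M_t\,d\nu\le e^\Lambda\quad\text{throughout the phase.}\tag{B.1}$$

In round $s$, the quantity $\|S\|^2$ increases by $\|z_s\|^2/4+\epsilon_sw_s$. Here $w_s$ is the inner product of $z_s$ with the previous value of $S$. That value has norm below $1$, so $|w_s|\le\|z_s\|$. Consequently,
$$\exp\Big(-\tfrac14\sum_s\epsilon_sw_s-\tfrac1{32}\sum_s\|z_s\|^2\Big)$$
is a supermartingale. With probability at least $1-e^{-\Lambda}$, it never exceeds $e^\Lambda$. In that case,
$$\sum_s\|z_s\|^2\le8\sum_i\|S_i\|^2+32\Lambda\quad\text{throughout the phase.}\tag{B.2}$$

There are at most $T$ phases, and $2Te^{-\Lambda}=\delta/2$. We work from now on with the event, of probability at least $1-\delta$, on which all estimates are correct and (B.1) and (B.2) hold in every phase.

**Step 2: the normalizing constant.** Let $b$ be the number of completed blocks in the phase. Let $F$ be the current function, with the term $\eta(\log\cosh S-H)$ of any unfinished block added to it.

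By Lemma 5, some $\rho_j$ is at least $1-80d/n$ whenever pruning occurs. The selected index therefore has $\rho_j\ge1-100d/n$. So pruning increases $\log Z$ by at most $200d/n=\eta\kappa$.

Since $Z(0)=1$, Lemma 3 gives
$$\frac{\log Z(F)}\eta\le\frac\lambda2\sum_s\|z_s\|^2+\sum_i\Big(3\kappa-\frac\lambda2|h_i|^2-\frac{\|S_i\|^2}{108}\Big).$$
Insert (B.2), and use $1/108-4\lambda\ge\lambda/2=5\kappa$. This yields
$$\frac{\log Z(F)}\eta\le16\lambda\Lambda+\sum_i\big\{3\kappa-5\kappa(|h_i|^2+\|S_i\|^2)\big\}.$$
Every completed block has $|h_i|^2+\|S_i\|^2\ge1$. Hence
$$\eta^{-1}\log Z(F)\le16\lambda\Lambda+3\kappa-2\kappa b.\tag{B.3}$$

**Step 3: regret within a phase.** Put $W(u)=\sum_s\log\{1+z_s(u)\}$. Pruning only lowers $F$, so $F\le\eta\sum_i(\log\cosh S_i-H_i)$. Therefore $e^W\le M_te^{-F/\eta}$ on $K$.

With $\theta=\eta/(1+\eta)$, Hölder's inequality and (B.1) give
$$\int e^{\theta W}d\nu\le\Big(\int M_t\,d\nu\Big)^\theta Z(F)^{1-\theta}\le e^{\theta\Lambda}Z(F)^{1-\theta}.\tag{B.4}$$

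Fix $u\in K$. The set $(1-\xi)^2u+\xi K_0$ lies in $K_0$ and has $\nu$-measure $\xi^d$. Each of its points $v$ is a convex combination of points of $K$ that gives weight $(1-\xi)^2$ to $u$. The function $1+z_s$ is affine and nonnegative on $K$, so
$$1+z_s(v)\ge(1-\xi)^2\{1+z_s(u)\}.$$
As $(1-\xi)^T\ge1/e$, it follows that $W(v)\ge W(u)-2$. The left side of (B.4) is thus at least $\xi^de^{\theta\{W(u)-2\}}$. Together with (B.3), this gives
$$W(u)\le2+(1+\eta^{-1})d\log(T+1)+\Lambda+\eta^{-1}\log Z(F)\le A-2\kappa b.\tag{B.5}$$

**Step 4: summing over phases.** By (3.1), the regret in phase $k$ is at most $2^k\sup_uW(u)/\alpha$. By (B.5), we always have $\sup_uW(u)\le A$. In a completed phase, $b=J$ and $\sup_uW(u)\le-2A$. If round $t$ lies in phase $k$, then
$$\alpha\,\mathrm{Reg}_t\le2^kA-2A\sum_{j=3}^{k-1}2^j=(16-2^k)A\le8A.\qquad∎$$

### B.2 Proof of Theorem 2

By Lemma 2, one round of phase $k$ increases $|h|$ and $\|S\|$ by at most $2^{2-k}$. A completed block of that phase therefore contains at least $2^{k-2}$ rounds. So phase $k$ can be completed only if $k\le2+\log_2T$, and at most $1+\log_2T$ phases are started. This proves (a).

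Since $x_t\in K_0$, we have $x_t+\xi r\mathbb B\subset K$. By (3.1), $\|a_t\|_2\le(T+1)/r$. The function $\log\cosh$ and its tangents are $1$-Lipschitz. Hence every $F$ and $F^{(j)}$ is $L$-Lipschitz with $L=T(T+1)/r$. Each can be evaluated in $O(nd)=O(d^2)$ operations.

By Proposition A.1, steps 1 and 4 of a block cost $\mathrm{poly}\{d,\log(T/\delta),\log(R/r)\}$. A round of step 2 costs $O(d^2)$ and makes no query. Together with (a), this proves (b) and (c).

The algorithm stores $O(n)$ affine functions, a constant number of matrices and the workspace of the sampler. These occupy $O(d^2)$ registers. ∎

## C Lemmas and their proofs

### C.1 Lemmas for one block

**Lemma 1 (Scalar inequality).** *For $z\ge-1$, we have $(1+z)e^{-z}\cosh(z/2)\le1$.*

*Proof.* Equality holds at $z=0$. For $z>-1$, the logarithmic derivative of the left side is
$$\tfrac12\tanh(z/2)-\frac z{1+z}.$$
Both terms have the sign of $z$, and $|\tfrac12\tanh(z/2)|\le\min(|z|/4,1/2)\le|z|/(1+z)$. The left side is therefore maximized at $z=0$. ∎

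In Lemmas 2 and 3, $F$ is the function at the start of a block and $(m,C)$ is accurate for it. We write $\mu=\mu_F$ and $\Sigma=\Sigma_F$, and let $U\sim\pi_F$. For an affine $\ell$, the standard deviation $\sigma$ of $\ell(U)$ satisfies
$$|\nabla\ell|/\sqrt2\le\sigma\le|\nabla\ell|,\qquad|\mathbb E\ell(U)-\ell(m)|\le\kappa\sigma/2.\tag{C.1}$$

**Lemma 2 (Local gradient bound).** *In every round of the block, $x_t\in K_0$ and $|a_t|\le\|z_t\|\le4\gamma\le1/2$. In particular, $|h|\le3/2$ and $\|S\|\le5/4$ throughout the block.*

*Proof.* By (F1) and (F2), $\max_{u\in K_0}a^\top(u-\mu)\ge\|a\|_\Sigma/e$ for every $a$. Thus $K_0$ contains the ball of radius $1/e$ about $\mu$ in the norm $\|\cdot\|_{\Sigma^{-1}}$.

Before the round, $|h|<1$. Hence
$$\|x_t-\mu\|_{\Sigma^{-1}}\le\kappa/2+\sqrt2\lambda<0.002.$$
So $K_0$ contains the ball of radius $0.36$ about $x_t$ in the same norm.

Since $z_t\ge-\gamma$ on this ball, $0.36\|a_t\|_\Sigma\le\gamma$. It follows that $|a_t|\le3.93\gamma$. Finally, $|z_t(m)|=\lambda|a_t^\top Ch|\le\lambda|a_t|$, which gives $\|z_t\|\le4\gamma$. ∎

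**Lemma 3 (Effect of a block).** *After any number of rounds of the block, the function $F^+=F+\eta(\log\cosh S-H)$ satisfies*
$$\frac1\eta\log\frac{Z(F^+)}{Z(F)}\le\frac\lambda2\sum_t\|z_t\|^2-\frac\lambda2|h|^2-\frac{\|S\|^2}{108}+2\kappa.$$

*Proof.* The rule for $x_t$ gives
$$H(m)=-\lambda\sum_{s<t}a_t^\top Ca_s=\frac\lambda2\Big(\sum_t|a_t|^2-|h|^2\Big).$$
Also $H(u)=H(m)+h^\top(m-u)$. The left side of the claim therefore equals $H(m)+\eta^{-1}\log\mathbb Ee^{\eta Y}$, where
$$Y=h^\top(m-U)-\log\cosh S(U).$$

We first bound $\mathbb EY$. Let $\sigma$ be the standard deviation of $S(U)$, and put $c=\mathbb E|S(U)|$. Then $c\ge|\mathbb ES(U)|$, and (F2) implies $c\ge\sigma/4$. By (C.1),
$$|S(m)|\le(1+2\kappa)c,\qquad|\nabla S|\le4\sqrt2\,c.$$
Hence $c\ge\|S\|/6$. We have $\log\cosh y\ge y^2/3$ on $[0,1]$, so Jensen's inequality gives $\mathbb E\log\cosh S(U)\ge\|S\|^2/108$. By (C.1) and Lemma 2, $|h^\top(m-\mu)|\le\kappa$. Thus
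$$\mathbb EY\le\kappa-\|S\|^2/108.$$

Next, $|Y|\le|h^\top(m-U)|+|S(U)|$. The two affine variables on the right have absolute means summing to at most $1.3$. Their standard deviations sum to at most $2.75$. By (F3),
$$\mathbb P(|Y|>1.3+2.75y)\le2e^{1-y}.$$
This implies $\mathbb P(|Y|>4y)\le2e^{1-y}$ for all $y\ge0$, since the bound is trivial for $y\le1.5$. Therefore $\mathbb E|Y|^j\le2e\,4^jj!$, and
$$\mathbb Ee^{\eta Y}\le1+\eta\mathbb EY+2e\sum_{j\ge2}(4\eta)^j\le1+\eta\mathbb EY+100\eta^2.$$
Take logarithms, and use $100\eta=\kappa$ and $|a_t|\le\|z_t\|$. ∎

### C.2 Lemmas for pruning

**Lemma 4 (Removing a convex penalty on a half-line).** *Let $q$ be log-concave and integrable on $(0,\infty)$. Let $\psi$ be convex and continuously differentiable, with $\psi(0)=\psi'(0)=0$. Suppose that*
$$p:=\int_0^\infty qe^{-\psi}\ge\frac14,\qquad w:=\int_0^\infty y\psi'(y)q(y)e^{-\psi(y)}\,dy\le\frac1{100}.$$
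*Then $\int_0^\infty q\le pe^{20w}$.*

*Proof.* Let $Q(y)=\int_0^yq$ and $Q_\infty=Q(\infty)$. Put $I(y)=\min\{Q(y),Q_\infty-Q(y)\}$. We claim that
$$I(y)\le e\,y\,q(y).\tag{C.2}$$
Outside the interior of the support of $q$, we have $I(y)=0$. At an interior point, log-concavity gives a real $k$ such that $q(s)\le q(y)e^{-k(s-y)}$ for all $s$. If $ky\le1$, then $Q(y)\le e\,y\,q(y)$. Otherwise, $Q_\infty-Q(y)\le q(y)/k\le y\,q(y)$. This proves (C.2).

Choose $c$ with $Q(c)=Q_\infty/2$. Let $I_1$ and $I_2$ be the integrals of $I\psi'e^{-\psi}$ over $(0,c)$ and $(c,\infty)$. Both are nonnegative, and $I_1+I_2\le ew$ by (C.2). Integration by parts gives
$$\int_0^cqe^{-\psi}=\tfrac12Q_\infty e^{-\psi(c)}+I_1,\qquad\int_c^\infty qe^{-\psi}=\tfrac12Q_\infty e^{-\psi(c)}-I_2.$$
Consequently,
$$Q_\infty e^{-\psi(c)}\le p+ew,\qquad\int_c^\infty qe^{-\psi}=\frac{p-I_1-I_2}2\ge\frac19.$$

For $y\ge c$, convexity gives $y\psi'(y)\ge\psi(y)\ge\psi(c)$. Hence $w\ge\psi(c)/9$. We conclude that
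$$Q_\infty\le p(1+4ew)e^{9w}\le pe^{20w}.\qquad∎$$

**Lemma 5 (Pruning).** *Let $F=\ell+\sum_{j=1}^n\phi(S_j)$, where $\ell,S_1,\dots,S_n$ are affine, $\phi$ is convex and continuously differentiable, and $n\ge400d$. Let $(m',C')$ be accurate for $F$. Obtain $F^{(j)}$ by replacing $\phi(S_j)$ with its tangent at $m'$. Then, for some $j$,*
$$Z(F^{(j)})\le e^{80d/n}Z(F).$$

*Proof.* Let $U\sim\pi_F$ and $\mu=\mu_F$. For $s\in[0,1)$, a change of variables gives
$$\int e^{-F(u+s(\mu-u))}\,d\nu(u)\le(1-s)^{-d}Z(F),$$
with equality at $s=0$. Differentiating at $s=0$ yields $\mathbb E\nabla F(U)^\top(U-\mu)\le d$. The affine part of $F$ contributes zero, so
$$\sum_{j=1}^n\mathrm{Cov}\{\phi'(S_j(U)),S_j(U)\}\le d.$$
Fix $j$ for which the covariance is at most $d/n$. If $S_j$ is constant, then $F^{(j)}=F$ and we are done. Otherwise, put
$$s_0=S_j(m'),\qquad Y=S_j(U)-s_0,\qquad\psi(y)=\phi(s_0+y)-\phi(s_0)-\phi'(s_0)y.$$

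By (F1), (F2) and (C.1), the events $\{Y>0\}$ and $\{Y<0\}$ each have probability at least $1/e-\kappa\ge1/4$. Let $Y'$ be an independent copy of $Y$. Since $\psi'$ is nondecreasing and $\psi'(0)=0$,
$$\begin{aligned}\frac dn&\ge\mathbb E\big[\{\psi'(Y)-\psi'(Y')\}(Y-Y');\,Y>Y'\big]\\&\ge\mathbb E\big[Y\psi'(Y);\,Y>0>Y'\big]\ \ge\ \tfrac14\,\mathbb E\big[Y\psi'(Y);\,Y>0\big].\end{aligned}$$
In the same way, $\mathbb E[Y\psi'(Y);Y<0]\le4d/n$.

Let $q$ be the density of the image of the measure $e^{-F^{(j)}}d\nu/Z(F)$ under $u\mapsto S_j(u)-s_0$. It is log-concave, and $\int q=Z(F^{(j)})/Z(F)$. Moreover, $Y$ has density $qe^{-\psi}$. Apply Lemma 4 on each half-line, with $w\le4d/n\le1/100$. Adding the two bounds gives $\int q\le e^{80d/n}$. ∎

## References

Alon, N., Matias, Y. and Szegedy, M. (1999). The space complexity of approximating the frequency moments. *J. Comput. Syst. Sci.*, 58.

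Bai, H., Zhang, Y. and Zhang, L. (2026). Online Newton Step without Mahalanobis projections. arXiv:2612.36679.

Bertsimas, D. and Vempala, S. (2004). Solving convex programs by random walks. *J. ACM*, 51.

Blum, A. and Kalai, A. (1999). Universal portfolios with and without transaction costs. *Mach. Learn.*, 35.

Clarkson, K. L. and Woodruff, D. P. (2015). Sketching for M-estimators: a unified approach to robust regression. *SODA*.

Cover, T. M. (1991). Universal portfolios. *Math. Finance*, 1.

Hazan, E., Agarwal, A. and Kale, S. (2007). Logarithmic regret algorithms for online convex optimization. *Mach. Learn.*, 69.

Jézéquel, R., Ostrovskii, D. M. and Gaillard, P. (2022). Efficient and near-optimal online portfolio selection. arXiv:2209.13932.

Jouanne, V., Santoni, M. L. and Scullin, M. L. (2026). Online portfolio selection with regret $O(d\log T)$ in memory and time per round independent of $T$. arXiv:2612.38058.

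Kalai, A. and Vempala, S. (2002). Efficient algorithms for universal portfolios. *J. Mach. Learn. Res.*, 3.

Lovász, L. and Vempala, S. (2006). Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. *FOCS*.

Lovász, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. *Random Struct. Algorithms*, 30.

Luo, H., Wei, C.-Y. and Zheng, K. (2018). Efficient online portfolio with logarithmic regret. *NeurIPS*.

Mhammedi, Z. and Gatmiry, K. (2023). Quasi-Newton steps for efficient online exp-concave optimization. *COLT*.

Mhammedi, Z. and Rakhlin, A. (2022). Damped online Newton step for portfolio selection. *COLT*.

Ordentlich, E. and Cover, T. M. (1998). The cost of achieving the best portfolio in hindsight. *Math. Oper. Res.*, 23.

Robbins, H. (1970). Statistical methods related to the law of the iterated logarithm. *Ann. Math. Statist.*, 41.

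Tsai, C.-E., Cheng, H.-C. and Li, Y.-H. (2022). Online self-concordant and relatively smooth minimization, with applications to online portfolio selection and learning quantum states. arXiv:2210.00997.

Tseng, W.-F., Chen, K.-C., Xiao, Z.-H. and Li, Y.-H. (2023). Online learning quantum states with the logarithmic loss via VB-FTRL. arXiv:2311.04237.

Vaidya, P. M. (1996). A new algorithm for minimizing convex functions over convex sets. *Math. Program.*, 73.

van der Hoeven, D., van Erven, T. and Kotłowski, W. (2018). The many faces of exponential weights in online learning. *COLT*.

van Erven, T., van der Hoeven, D., Kotłowski, W. and Koolen, W. M. (2020). Open problem: fast and optimal online portfolio selection. *COLT*.

Wang, Y.-H., Zhao, P. and Zhou, Z.-H. (2026). A simple, optimal and efficient algorithm for online exp-concave optimization. *COLT*.

Zimmert, J., Agarwal, N. and Kale, S. (2022). Pushing the efficiency-regret Pareto frontier for online learning of portfolios and quantum states. *COLT*.
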